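\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{dfn}[thrm]{Definition}

\numberwithin{equation}{section}

\newcommand{\Rn}{\mathbb R^n}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Harmonic measure in Lipschitz domains]{Absolute continuity of harmonic measure for arbitrary H\"ormander type operators in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{\textbf{Introduction}}

Let $X_0,X_1,...,X_m$ be $C^\infty$ real vector fields in $\Rn$, $n\geq 2$, and set
\begin{equation}\label{L}
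L\ =\ \sum_{j=1}^m X_j^2\ +\ X_0\ .
\end{equation}
The subject of this paper is the Dirichlet problem
\begin{equation}\label{DP}
Lu=0\quad\text{in } D\ ,\qquad u=f\quad\text{on } \p D\ ,
\end{equation}
where $D$ is a bounded connected open set whose boundary is Lipschitz in the Euclidean sense. We prove that the harmonic measure of \eqref{DP} is absolutely continuous with respect to surface measure, however $L$ degenerates and wherever the characteristic points lie. The case of principal interest is that of a sub-Laplacian
\begin{equation}\label{sublap}
L\ =\ -\sum_{j=1}^m X_j^*X_j\ ,
\end{equation}
which corresponds to $X_0=\sum_j(\dv X_j)X_j$, under H\"ormander's condition
\begin{equation}\label{strong}
\operatorname{rank}\ Lie[X_1,...,X_m]\ \equiv\ n\ .
\end{equation}
The heat and Kolmogorov operators satisfy only the weaker condition
\begin{equation}\label{weak}
\operatorname{rank}\ Lie[X_0,X_1,...,X_m]\ \equiv\ n\ ,
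\end{equation}
which still gives hypoellipticity \cite{H}. Our first theorem assumes neither.

For the Laplacian, Dahlberg \cite{Da1} proved that in a Lipschitz domain harmonic and surface measure have the same null sets, and that the Poisson kernel is square integrable. Jerison and Kenig \cite{JK} then derived this from a Rellich identity. For degenerate operators, smooth non-characteristic boundaries are well understood, see \cite{KN}, \cite{BKS}, \cite{Ca}. Bounded domains, however, usually have characteristic points, where $X_1,...,X_m$ are all tangent to the boundary. There solutions may be merely H\"older continuous even for real analytic data \cite{J1}. Following earlier work in groups \cite{LU}, \cite{CGN1}, Capogna, Garofalo and Nhieu \cite{CGN2} obtained a counterpart of Dahlberg's theorem for \eqref{sublap} under four hypotheses. Their domains are $C^\infty$, are non-tangentially accessible for the Carnot-Carath\'eodory distance, satisfy a uniform outer ball condition, and have upper Ahlfors regular perimeter.

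Below smoothness, the results we know concern special operators and non-characteristic graphs. Orponen and Villa \cite{OV} treated the first Heisenberg group and Lipschitz graphs invariant under vertical translations. For the heat operator, the theory of \cite{FS}, \cite{LM} concerns graphs in a space direction. For Kolmogorov operators, Litsg{\aa}rd and Nystr\"om \cite{LN} consider graphs in a diffusive direction which do not depend on the corresponding transport variable. (In these parabolic works the graphs may be rougher in the remaining variables than ours.) For the kinetic Langevin process, general smooth domains have been studied only recently \cite{RR}, \cite{R}. Three difficulties stand in the way of a general theorem.

\medskip

1) In the geometry of $L$ a Lipschitz domain has no scale invariant structure. Even a smooth one can have irregular boundary points \cite{HH}. The doubling and comparison theorems of \cite{CG}, on which \cite{CGN2} rests, are therefore not available. Moreover, the characteristic set can now have positive surface measure \cite{Ba}.

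2) The Rellich identity requires a vector field transversal to $\p D$. At a characteristic point such a field is not a combination of $X_1,...,X_m$, and it produces derivatives which the natural energy does not control.

3) In the presence of a drift there is no $L^p$ estimate to be proved. We shall exhibit a planar Lipschitz domain in which the Poisson kernel of the heat operator belongs to no $L^p$ with $p>1$.

\medskip

To state the results, let $\sigma$ be the surface measure on $\p D$ and $\nu$ the outer unit normal, which exists $\sigma$-a.e. As in \cite{CGN2} we set
\[
W\ =\ \Big(\sum_{j=1}^m\langle X_j,\nu\rangle^2\Big)^{1/2}\ ,\qquad d\sigma_X\ =\ W\,d\sigma\ ,\qquad \Sigma\ =\ \{W=0\}\ .
\]
Thus $\sigma_X$ is the horizontal perimeter measure and $\Sigma$ is the characteristic set.

\begin{dfn}
Let $\xi_t$ be the diffusion generated by $L$, and let $\tau$ be its first exit time from $D$. The \emph{harmonic measure} with pole at $x\in D$ and the \emph{averaged harmonic measure} are
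\[
\omega^x(E)\ =\ \PP_x(\tau<\infty,\ \xi_\tau\in E)\ ,\qquad \omega(E)\ =\ \int_D\omega^x(E)\,dx\ .
\]
We write $H_f(x)=\int f\,d\omega^x$.
\end{dfn}

Under \eqref{strong}, $H_f$ is the Perron-Wiener-Brelot solution of \eqref{DP}, as one sees by exhausting $D$ with regular domains \cite{B} and using It\^o's formula. Hence $\omega^x$ is the measure studied in \cite{CGN2}. Without a rank condition $\omega^x$ can be a point mass, and this is the reason for averaging. Our main result is the following.

\begin{thrm}\label{T:main}
Let $X_0,...,X_m$ be arbitrary $C^\infty$ vector fields and let $D$ be a bounded Lipschitz domain. Then
\[
W\,d\sigma\ \ll\ d\omega\ \ll\ \big(W+\langle X_0,\nu\rangle^+\big)\,d\sigma\ .
\]
In particular $\omega\ll\sigma$.
\end{thrm}

The measure on the right is carried by the part of the boundary on which Fichera \cite{Fi} prescribes data in a smooth domain. A rank condition allows us to fix the pole.

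\begin{thrm}\label{T:pole}
Let $D$ be a bounded Lipschitz domain.

(i) If \eqref{weak} holds, then for every compact $F\subset D$ there is $C_F$ such that $\omega^x\leq C_F\,\omega$ for $x\in F$. Hence the Poisson kernel $P(x,\cdot)=d\omega^x/d\sigma$ exists for every $x\in D$.

(ii) If \eqref{strong} holds, then $\sigma_X\ll\omega^x\ll\sigma$ for every $x\in D$. If in addition $D$ is $C^{1,1}$, these three measures are mutually absolutely continuous.
\end{thrm}

For sub-Laplacians we also obtain Dahlberg's $L^2$ estimate.

\begin{thrm}\label{T:L2}
Let $L$ be a sub-Laplacian \eqref{sublap} satisfying \eqref{strong}, and let $D$ be a bounded Lipschitz domain. For every $x\in D$ the measures $\omega^x$ and $\sigma_X$ are mutually absolutely continuous. The kernel $K(x,\cdot)=d\omega^x/d\sigma_X$, set equal to zero on $\Sigma$, satisfies
\[
\sup_{x\in F}\ \int_{\p D}K(x,y)^2\,d\sigma(y)\ <\ \infty\qquad\text{for every compact } F\subset D\ .
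\]
\end{thrm}

The integral is taken with respect to the larger measure $\sigma$. It therefore controls both $K$ in $L^2(d\sigma_X)$ and $P=WK$ in $L^2(d\sigma)$.

Let $d$ be the Carnot-Carath\'eodory distance of $X_1,...,X_m$. Nontangential convergence at $y\in\p D$ means convergence within each of the regions
\[
\Gamma_\alpha(y)\ =\ \{x\in D\mid d(x,y)\leq(1+\alpha)\,d(x,\p D)\}\ ,\qquad\alpha>0\ .
\]

\begin{thrm}\label{T:DP}
Let $L$ and $D$ be as in Theorem \ref{T:L2}, and suppose that $fW\in L^2(\p D,d\sigma)$. This is the case if $f\in L^2(d\sigma_X)$ or $f\in L^2(d\sigma)$. Then $LH_f=0$ in $D$, one has $\sup_F|H_f|\leq C_F\|fW\|_{L^2(d\sigma)}$ for compact $F\subset D$, and $H_f$ converges nontangentially to $f$ at $\sigma_X$-a.e. boundary point. It is the only solution with these limits whose absolute value is majorized by $H_g$ for some $g\in L^1(d\omega^x)$.
\end{thrm}

Thus none of the four hypotheses of \cite{CGN2} is needed for mutual absolute continuity, or for solving \eqref{DP} with $L^2$ data. Those hypotheses do give more, namely scale invariant reverse H\"older inequalities and bounds for the nontangential maximal function. We make no such claim here.

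The upper bounds in Theorems \ref{T:main} and \ref{T:L2} use no Green function and no Harnack inequality. We approximate the diffusion by a random walk in the group of diffeomorphisms. For a short time this walk moves $\p D$ through a family of Lipschitz graphs, and over each point at most one of these graphs is strictly the highest. In the absence of drift, time reversal turns this remark into an $L^2(d\sigma)$ bound for the probability of staying in $D$. On the real line this is the classical argument behind Sparre Andersen's theorem \cite{SA}, see also Peres \cite{Pe}. A drift destroys the symmetry. We show, however, that most exiting particles have stayed far enough from the boundary for the drift to be removed from their past, and that the others leave at a bounded rate. The lower bound comes from a separate estimate for the logarithm of the Poisson kernel.

The plan of the paper is as follows. Section \ref{S:prelim} contains preliminary facts on stochastic flows. In section \ref{S:walk} we introduce the random walk and prove the key estimate, Lemma \ref{L:key}. Section \ref{S:short} converts it into a bound for the exit measure in short time. The logarithmic estimate is in section \ref{S:log}. Theorems \ref{T:main}, \ref{T:pole} and \ref{T:L2} are proved in section \ref{S:proofs}, and Theorem \ref{T:DP} in section \ref{S:DP}. Section \ref{S:ex} contains examples and open problems.

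\section{\textbf{Preliminaries}}\label{S:prelim}

Euclidean balls are denoted by $B(x,r)$. Since $\omega^x$ depends only on the coefficients in $D$, we may assume that all the vector fields are supported in a ball $B(0,R)$. For a sub-Laplacian we cut off $X_1,...,X_m$ and keep the form \eqref{sublap}. The Stratonovich equation
\[
d\xi\ =\ \sqrt2\,\sum_{j=1}^m X_j(\xi)\circ dB^j+X_0(\xi)\,dt
\]
then generates a flow of diffeomorphisms $\Phi_{s,t}$, equal to the identity outside $B(0,R)$. Almost surely, $(s,t)\mapsto\Phi_{s,t}$ is continuous in the $C^1$ topology \cite[Chapter 4]{Ku}. The semigroup $\mathcal P_tf(x)=\EE_xf(\xi_t)$ preserves $C_0^\infty$, and $\frac{d}{dt}\int\mathcal P_tf=\int(L^*1)\mathcal P_tf$. Hence $\int\mathcal P_tf\leq e^{Ct}\int f$ for $f\geq0$.

We set $\omega_t(E)=\int_D\PP_x(\tau<t,\ \xi_\tau\in E)\,dx$. Let $0<\eta\leq1$ and $v(x)=\mathbf 1_D(x)\PP_x(\tau<\eta,\ \xi_\tau\in E)$. The Markov property gives
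\begin{equation}\label{markov}
\omega_t(E)\ \leq\sum_{0\leq k\leq2t/\eta}\int_D\EE_x\big[v(\xi_{k\eta/2});\ \tau>k\eta/2\big]\,dx\ \leq\ \frac{C_t}{\eta}\ \omega_\eta(E)\ ,
\end{equation}
with $C_t$ independent of $\eta$. When the domain varies we write $\omega(E;D)$. From the definition,
\begin{equation}\label{compare}
\omega(E;D)\ \leq\ \omega(E;D')\qquad\text{if } D\subset D'\text{ and } E\subset\p D\cap\p D'\ .
\end{equation}

There are $r_o>0$ and $M\geq1$ with the following property. For each $y_o\in\p D$, after a rotation about the origin, $D\cap B(y_o,r_o)=\Om\cap B(y_o,r_o)$, where
\[
\Om\ =\ \{\rho>0\}\ ,\qquad\rho(x)\ =\ x_n-\varphi(x')\ ,\qquad x=(x',x_n)\ ,
\]
and $\rho$ is $M$-Lipschitz in $\Rn$. We call this a chart at $y_o$, and write $\hat x=(x',\varphi(x'))$. For a diffeomorphism $\Psi$ of $\Rn$ let
\[
[\Psi]\ =\ \max\big\{\sup|\Psi(x)-x|\ ,\ \sup\|D\Psi(x)-I\|\big\}\ .
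\]
By the chain rule,
\begin{equation}\label{compose}
[\Psi],\ [\Psi']\ \leq\ \eps\ \leq\ \tfrac12\qquad\Longrightarrow\qquad[\Psi'\Psi^{-1}]\ \leq\ 4\eps\ .
\end{equation}
We fix $\eps_o\leq\min\{1/(2M),r_o/4\}$ so small that $[\Psi]\leq\eps_o$ implies $\det D\Psi\geq1/2$.

\begin{lemma}\label{L:graph}
If $[\Psi]\leq\eps_o$, then
\begin{equation}\label{mono}
\rho(\Psi(x+se_n))\ \geq\ \rho(\Psi(x))+s/2\ ,\qquad s\geq0\ .
\end{equation}
Moreover, $\Psi^{-1}(\Om)=\{x_n>\varphi_\Psi(x')\}$ for a $4M$-Lipschitz function $\varphi_\Psi$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
We have $|\Psi(x+se_n)-\Psi(x)-se_n|\leq\eps_os$ and $\rho(z+se_n)=\rho(z)+s$. This gives \eqref{mono}. The second assertion follows because $\rho\circ\Psi$ is $2M$-Lipschitz.
\end{proof}

\begin{lemma}\label{L:graze}
Let $\bar\tau$ be the first exit time from $\overline D$. Then $\PP_x(\tau<\bar\tau)=0$ for a.e. $x\in D$.
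\end{lemma}

\begin{proof}[\textbf{Proof}]
Fix a realization of the flow. For rationals $a<b$ such that $[\Phi_{a,s}]\leq\eps_o$ for all $s\in[a,b]$, let $N_{a,b}$ be the set of those $z$ whose trajectory $\{\Phi_{a,s}(z)\}_{a\leq s\leq b}$ lies in $\overline D$ and meets $\p D$. In a chart, $N_{a,b}$ is locally given by $\min_s\rho(\Phi_{a,s}(z))=0$. By \eqref{mono} this equation has at most one solution on each vertical line, so $|N_{a,b}|=0$. If the trajectory from $x$ has $\tau<\bar\tau$, then $\Phi_{0,a}(x)\in N_{a,b}$ for some $a<\tau<b$. Such points $x$ form a null set, and we conclude by Fubini's theorem.
\end{proof}

We shall combine this lemma with an elementary remark. Suppose that paths converge locally uniformly to a continuous path with $0<\tau=\bar\tau<\infty$. Then their exit times and exit points converge. This remains true if the approximating paths are observed only on time grids of vanishing mesh, or are stopped on leaving subdomains of $D$ which eventually contain each compact subset of $D$.

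\section{\textbf{A random walk of diffeomorphisms}}\label{S:walk}

In this section and the next we fix a decomposition
\begin{equation}\label{split}
X_0\ =\ \sum_{j=1}^m\beta_jX_j\ +\ Y\ ,
\end{equation}
where the functions $\beta_j$ and the vector field $Y$ are smooth and supported in $B(0,R)$. For Theorem \ref{T:main} we shall take $\beta_j=0$, and for Theorem \ref{T:L2} we shall take $Y=0$.

Let $h>0$ be small and put $\delta=h^2/(2m)$. Let $(j_k,s_k)$, $k\geq1$, be independent and uniformly distributed in $\{1,...,m\}\times\{-h,h\}$. Writing $e^{sZ}$ for the flow of a vector field $Z$, we set
\[
S_k=e^{s_kX_{j_k}}\ ,\qquad\Psi_k=S_k\Psi_{k-1}\ ,\qquad\Phi_k=e^{\delta Y}S_k\Phi_{k-1}\ ,\qquad\Psi_0=\Phi_0=\mathrm{id}\ ,
\]
and
\[
Z_k(x)\ =\ \prod_{i=1}^k\Big(1+\frac{s_i}{2}\,\beta_{j_i}(\Phi_{i-1}(x))\Big)\ .
\]
Each step $S_k$ has the same law as its inverse. Consider the random operators
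\[
U_kf\ =\ \big(1+s_k\beta_{j_k}/2\big)\ f\circ(e^{\delta Y}S_k)\ ,
\]
for which $U_1\cdots U_kf=Z_k\,f\circ\Phi_k$. Under the probability with density $Z_k(x)$, the sequence $\Phi_0(x),...,\Phi_k(x)$ is a Markov chain with transition operator $\EE U_1$ and jumps of size $O(h)$. By Taylor's formula, $\delta^{-1}(\EE U_1f-f)\to Lf$ uniformly for $f\in C_0^\infty$. Therefore this chain, run with time step $\delta$, converges in law to $\xi$ as $h\to0$, see \cite[Theorem 11.2.3]{SV2}.

Given $\eps>0$ we introduce the stopping time
\[
\zeta\ =\ \min\big\{k\ \big|\ \max\{[\Phi_k],\ [\Psi_k],\ \|Z_k-1\|_\infty\}>\eps\big\}\ .
\]
It does not depend on a starting point. If $h$ is small in terms of $\eps$, the three quantities in this definition are at most $2\eps$ for all $k\leq\zeta$.

\begin{lemma}\label{L:zeta}
If $N\delta\leq\eta\leq1$, then $\PP(\zeta\leq N)\leq C\eta/\eps^2$, with $C$ independent of $h$.
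\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $\|\cdot\|$ be the norm of the Sobolev space $H^q(\Rn)$, where $q>n/2+1$ is an integer. By the chain rule and a change of variable,
\[
\|U_1f\|^2\ =\ \sum_{|\alpha|,|\gamma|\leq q}\int c_{\alpha\gamma}(y;j_1,s_1)\,\p^\alpha f\,\p^\gamma f\,dy\ .
\]
The coefficients are smooth in $(y,s_1)$, and equal the Kronecker symbol when $s_1=0$ or $|y|\geq R$. Averaging over the sign of $s_1$ removes the linear term, so $\EE\|U_1f\|^2\leq(1+Ch^2)\|f\|^2$. By independence, $\Pi_k=U_1\cdots U_k$ satisfies $\EE\|\Pi_kf\|^2\leq C\|f\|^2$ for $k\leq N$. For $f\in C_0^\infty$ write
\[
\Pi_kf-f\ =\ \sum_{i=1}^k\Pi_{i-1}(U_i-\EE U_i)f\ +\ \sum_{i=1}^k\Pi_{i-1}(\EE U_i-I)f\ .
\]
The first sum is an $H^q$-valued martingale. Since $\|(U_i-\EE U_i)f\|\leq C_fh$ and $\|(\EE U_i-I)f\|\leq C_fh^2$, Doob's inequality gives $\EE\max_{k\leq N}\|\Pi_kf-f\|^2\leq C_f\eta$.

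Let $\chi\in C_0^\infty$ equal $1$ on $B(0,R)$. We apply this bound with $f=\chi$, which controls $Z_k-1$. We apply it with $f=\chi x_i$ and the $\beta_j$ replaced by zero, which controls $\Phi_k$. Replacing $Y$ by zero as well controls $\Psi_k$. The embedding $H^q\subset C^1$ and Chebyshev's inequality finish the proof.
\end{proof}

We now fix a chart and put $\eps_1=\eps_o/4$. For $y\in\Rn$ let
\[
a_k(y)\ =\ \PP\big(\Psi_i(y)\in\Om\ \text{ and }\ [\Psi_i]\leq\eps_1\ \text{ for }1\leq i\leq k\big)\ ,\qquad a_0\equiv1\ .
\]
This is nonincreasing in $k$ and, by \eqref{mono}, nondecreasing in $y_n$. The following estimate is the heart of the paper.

\begin{lemma}\label{L:key}
There is $C=C(n,M,R)$ such that for every $h$ and every $k\geq1$
\[
\int_{\R^{n-1}}a_k(\hat y)^2\,dy'\ \leq\ \frac{C}{k}\ .
\]
\end{lemma}

\begin{proof}[\textbf{Proof}]
For $0\leq i\leq k$ consider the random set
\[
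A_i=\big\{y'\ \big|\ \Psi_l\Psi_i^{-1}(\hat y)\in\Om\ \text{ and }\ [\Psi_l\Psi_i^{-1}]\leq\eps_1\ \text{ for all }l\neq i,\ 0\leq l\leq k\big\}\ .
\]
The maps with $l>i$ form a walk with steps $S_{i+1},...,S_k$. Those with $l<i$ form an independent walk with steps $S_i^{-1},...,S_1^{-1}$. By the symmetry of the steps,
\begin{equation}\label{product}
\PP(y'\in A_i)\ =\ a_i(\hat y)\,a_{k-i}(\hat y)\ \geq\ a_k(\hat y)^2\ .
\end{equation}

We claim that $\sum_i|A_i|\leq C$ for every realization. We may assume that some $A_i$ is not empty. Since $\Psi_l=(\Psi_l\Psi_i^{-1})(\Psi_0\Psi_i^{-1})^{-1}$, \eqref{compose} then gives $[\Psi_l]\leq\eps_o$ for all $l\leq k$. Let
\[
G_i\ =\ \big\{|x'|<R\ \big|\ \varphi_{\Psi_i}(x')>\varphi_{\Psi_l}(x')\ \text{ for all }l\neq i\big\}\ .
\]
These sets are pairwise disjoint. Let $y'\in A_i$ and $x=\Psi_i^{-1}(\hat y)$. Then $x$ lies on the graph of $\varphi_{\Psi_i}$ and strictly above all the other graphs. Also $|x|<R$, since points outside $B(0,R)$ do not move. Thus $x'\in G_i$. It follows that $A_i$ is contained in the image of $G_i$ under the map $x'\mapsto\big(\Psi_i(x',\varphi_{\Psi_i}(x'))\big)'$, which is $10M$-Lipschitz by Lemma \ref{L:graph}. Hence
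\[
\sum_i|A_i|\ \leq\ (10M)^{n-1}\sum_i|G_i|\ \leq\ C\ .
\]
Taking expectations and using \eqref{product}, we obtain the lemma.
\end{proof}

\section{\textbf{The exit measure in short time}}\label{S:short}

We keep the chart at $y_o$. For $\eps>0$, and for a compact set $E\subset\p D\cap B(y_o,r_o/4)$, let
\begin{align*}
E_\eps\ &=\ \{x'\mid\dist(\hat x,E)\leq20M\eps\}\ ,\\
\lambda_\eps(x')\ &=\ \operatorname*{ess\,sup}_{z\in B(\hat x,20M\eps)}\big(-\langle Y(\hat x),\nabla\rho(z)\rangle\big)^+\ +\ C_o\,\eps\,\|Y\|_{C^1}\ ,
\end{align*}
where $C_o=C_o(n,M)$ is sufficiently large. Note that $\lambda_\eps\equiv0$ when $Y=0$.

\begin{prop}\label{P:short}
For every $0<\eps\leq\eps_o/32$ there exist $\eta\in(0,1]$ and a nonnegative $g\in L^2(\p\Om,d\sigma)$ such that, for all $E$ as above,
\[
\omega_\eta(E)\ \leq\ \int_Eg\,d\sigma_X\ +\ 8\eta\int_{E_\eps}\lambda_\eps(x')\,dx'\ .
\]
\end{prop}

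\begin{proof}[\textbf{Proof}]
By Lemma \ref{L:zeta} we can choose $\eta$ so that $N=\lfloor\eta/\delta\rfloor$ satisfies $\PP(\zeta\leq N)\leq1/8$ for all small $h$. Let $N_*=\min\{\zeta,N\}$. Fix a continuous $f\geq0$ with compact support in $B(y_o,r_o/2)$. We write $x^k=\Phi_k(x)$, and let $T=T(x)$ be the first $k$ for which $x^k\notin D$.

\medskip

\noindent\emph{Step 1: reduction to the times $k\leq N_*$.} Put
\[
v(x)\ =\ \EE\big[Z_T(x)f(x^T);\ T\leq N\big]\ ,\qquad\mu_h\ =\ \int_Dv\,dx\ <\ \infty\ .
\]
The convergence of the chain, Lemma \ref{L:graze} and Fatou's lemma give
\begin{equation}\label{lsc}
\int f\,d\omega_\eta\ \leq\ \liminf_{h\to0}\mu_h\ .
\end{equation}
By the Markov property at time $\zeta$, the contribution of the event $\{\zeta<T\leq N\}$ to $\mu_h$ is at most
\[
\EE\Big[\mathbf 1_{\{\zeta<N\}}\int Z_\zeta(x)\,(\mathbf 1_Dv)(\Phi_\zeta(x))\,dx\Big]\ \leq\ 4\,\PP(\zeta<N)\,\mu_h\ \leq\ \frac{\mu_h}2\ .
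\]
Here we used $Z_\zeta\leq2$ and $\det D\Phi_\zeta\geq1/2$. Absorbing this term, we find
\begin{equation}\label{good}
\mu_h\ \leq\ 4\ \EE\int_Df(x^T)\,\mathbf 1_{\{T\leq N_*\}}\,dx\ .
\end{equation}

\noindent\emph{Step 2: splitting the exiting particles.} Fix a realization, and let $\varphi_k=\varphi_{\Phi_k}$ for $k\leq N_*$. If $T(x)=k\leq N_*$ and $f(x^k)\neq0$, then $x^0,...,x^k$ lie in $B(y_o,r_o)$. So $k$ is also the first exit time from $\Om$, which means that
\[
x_n\ \in\ J_k(x')\ =\ \Big(\max_{i<k}\varphi_i(x')\ ,\ \varphi_k(x')\Big]\ .
\]
With $\lambda=\lambda_\eps(x')$, consider the smaller interval
\[
I_k(x')\ =\ \Big(\max_{i<k}\big\{\varphi_i(x')+2\lambda(k-i)\delta\big\}\ ,\ \varphi_k(x')\Big]\ .
\]
Either interval may be empty. The length of $J_k$ is the $k$-th increment of the running maximum of $\varphi_i$. The length of $I_k$ is the $k$-th increment of the running maximum of $\varphi_i-2\lambda i\delta$. Therefore
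\begin{equation}\label{slow}
\sum_{k=1}^{N_*}|J_k\setminus I_k|\ =\ \max_{k\leq N_*}\varphi_k\ -\ \max_{k\leq N_*}\,(\varphi_k-2\lambda k\delta)\ \leq\ 2\lambda\eta\ .
\end{equation}
If $x_n\in J_k(x')$, then $\rho(x^k)\leq0<\rho(x)$, so $|x-\hat x|=\rho(x)\leq2M\eps$. Hence $|x^i-\hat x|\leq4M\eps$ for all $i\leq k$. Let $f^r(z)=\sup_{B(z,r)}f$. By \eqref{slow}, the points with $x_n\in\bigcup_k(J_k\setminus I_k)$ contribute to the right-hand side of \eqref{good} at most
\begin{equation}\label{partone}
8\eta\int f^{20M\eps}(\hat x)\,\lambda_\eps(x')\,dx'\ .
\end{equation}

\noindent\emph{Step 3: removing the drift.} Let $k\leq N_*$, $x_n\in I_k(x')$ and $y=x^k$. We claim that
\begin{equation}\label{back}
\Psi_i\Psi_k^{-1}(y)\in\Om\quad\text{and}\quad[\Psi_i\Psi_k^{-1}]\leq\eps_1\ ,\qquad0\leq i<k\ .
\end{equation}
By \eqref{compose}, $[\Psi_i\Psi_l^{-1}]\leq8\eps\leq\eps_1$ for all $i,l\leq k$. Fix $i<k$ and set $z^l=\Psi_i\Psi_l^{-1}(x^l)$ for $i\leq l\leq k$. These points lie in $B(\hat x,20M\eps)$, and $z^i=x^i$. Since $\Psi_{l-1}^{-1}=\Psi_l^{-1}S_l$,
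\begin{align*}
z^l-z^{l-1}\ &=\ \Psi_i\Psi_l^{-1}\big(e^{\delta Y}S_lx^{l-1}\big)-\Psi_i\Psi_l^{-1}\big(S_lx^{l-1}\big)\\
&=\ \delta\,Y(\hat x)+O\big(\delta\eps\|Y\|_{C^1}\big)\ ,
\end{align*}
for $h$ small in terms of $\eps$. Summing in $l$, and recalling the definition of $\lambda$, we obtain
\[
\rho(z^k)\ \geq\ \rho(x^i)-\lambda(k-i)\delta\ .
\]
On the other hand, \eqref{mono} and the definition of $I_k$ give
\[
\rho(x^i)\ \geq\ \tfrac12\big(x_n-\varphi_i(x')\big)\ >\ \lambda(k-i)\delta\ .
\]
Thus $\rho(z^k)>0$, which proves \eqref{back}.

For fixed $y$, the event \eqref{back} has probability $a_k(y)$, by the symmetry of the steps. We change variable from $x$ to $y=\Phi_k(x)\notin\Om$, and then take expectations. It follows that the points with $x_n\in\bigcup_kI_k$ contribute to the right-hand side of \eqref{good} at most
\begin{equation}\label{parttwo}
8\sum_{k=1}^N\int_{\Rn\setminus\Om}f(y)\,a_k(y)\,dy\ .
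\end{equation}

\noindent\emph{Step 4: passage to the limit.} Let $b_h=\max_S(\varphi-\varphi_S)^+$, where $S$ ranges over the $2m$ maps $e^{\pm hX_j}$. If $y\notin\Om$ and $a_k(y)>0$ for some $k\geq1$, then one of these maps carries $y$ into $\Om$, and so $0\leq\varphi(y')-y_n\leq b_h(y')$. Clearly $b_h\leq Ch$. If $\varphi$ is differentiable at $y'$, then uniformly for $0\leq s\leq Ch$
\[
\rho\big(e^{\pm hX_j}(\hat y-se_n)\big)\ =\ -s\pm hX_j\rho(\hat y)+o(h)\ .
\]
Consequently
\begin{equation}\label{depth}
\limsup_{h\to0}\ b_h(y')/h\ \leq\ M\,W(\hat y)\qquad\text{for a.e. }y'\ .
\end{equation}
Since $a_k(y)\leq a_k(\hat y)$ for $y\notin\Om$, the quantity \eqref{parttwo} is at most
\[
8\int f^{Ch}(\hat y)\ \frac{b_h(y')}{h}\ g_h(y')\,dy'\ ,\qquad\text{where}\quad g_h(y')\ =\ h\sum_{k=1}^Na_k(\hat y)\ .
\]
Lemma \ref{L:key} gives
\[
\|g_h\|_{L^2}\ \leq\ Ch\sum_{k=1}^Nk^{-1/2}\ \leq\ C\sqrt\eta\ .
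\]
Along a sequence $h\to0$, which does not depend on $f$, the functions $g_h$ converge weakly in $L^2$ to some $g_o\geq0$. By \eqref{depth} and dominated convergence, $(f^{Ch}b_h/h-MfW)^+\to0$ in $L^2$. The upper limit of \eqref{parttwo} along this sequence is therefore at most $8M\int fWg_o\,dy'$. Together with \eqref{lsc} and \eqref{partone}, this gives, with $g=8Mg_o$,
\[
\int f\,d\omega_\eta\ \leq\ \int fg\,d\sigma_X\ +\ 8\eta\int f^{20M\eps}(\hat x)\,\lambda_\eps(x')\,dx'\ .
\]
It remains to let $f$ decrease to $\mathbf 1_E$.
\end{proof}

\section{\textbf{A logarithmic estimate for the Poisson kernel}}\label{S:log}

We turn to the lower bound, which needs only one transversal diffusive direction. The change of variable below is that of Dahlberg, Kenig and Stein \cite{Da2}. The integrations by parts follow the scheme of Kenig and Pipher \cite{KP}. For elliptic operators, the logarithm of the ratio of the Green function to the distance was used in \cite{FLM}. The point here is that no ellipticity constant enters.

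\begin{prop}\label{P:lower}
Let $M\geq1$, let $\varphi$ be $M$-Lipschitz with $\varphi(0)=0$, and let
\[
U\ =\ \{|x'|<3\ ,\ \varphi(x')<x_n<10M\}\ .
\]
Suppose that $X_1=\p_n$ near $\overline U$. If $E$ is the part of the graph of $\varphi$ over a compact set $E'\subset\{|x'|\leq1\}$ of positive measure, then
\[
\omega(E;U)\ \geq\ |E'|\ e^{-C/|E'|}\ ,
\]
with $C$ independent of $E$.
\end{prop}

\begin{proof}[\textbf{Proof}]
\emph{Step 1: regularization.} For small $\eps>0$, adjoin the fields $\sqrt\eps\,\p_1,...,\sqrt\eps\,\p_n$ to $X_1,...,X_m$. Replace $\varphi$ by a smooth $M$-Lipschitz function lying between $\varphi$ and $\varphi+\eps$. For large $\Lambda$ we have $Le^{\Lambda x_n}\geq c>0$ in $U$. Hence the expected exit times are bounded, both for the original problem and, uniformly in $\eps$, for the regularized ones. The regularized diffusions converge to $\xi$ locally uniformly in probability. By Lemma \ref{L:graze} their averaged harmonic measures converge weakly to $\omega(\cdot\,;U)$. The set $E'\times[-5M,5M]$ is closed and meets $\p U$ in $E$. It thus suffices to prove the estimate for the regularized problem, with $C$ independent of $\eps$. We now drop $\eps$ from the notation.

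Let $G$ be the Green function of the elliptic operator $L$ in $U$, and set $u(y)=\int_UG(x,y)\,dx$. Then $u>0$ and $L^*u=-1$. The function $u$ is smooth up to the open bottom of $U$ and vanishes there, with $\p_nu>0$ by Hopf's lemma. By Green's formula, the density of $\omega(\cdot\,;U)$ on the bottom, with respect to $dx'$, is
\begin{equation}\label{density}
k\ =\ \sum_{j\geq1}(X_j\rho)^2\ \p_nu\ \geq\ \p_nu\ .
\end{equation}
We have $\int_Uu=\int_U\EE_x\tau\,dx\leq C$. For $\psi\in C_0^\infty(U)$ we also have $\psi(y)=-\int G(x,y)L^*\psi(x)\,dx\leq\|L^*\psi\|_\infty u(y)$. Hence $\log u$ is bounded in $L^1$ on each compact subset of the original domain, uniformly in $\eps$.

\medskip

\noindent\emph{Step 2: flattening.} Let $\theta_s$ be a standard mollifier in $\R^{n-1}$, supported in $|x'|\leq s$, and let $\gamma=1/(2M)$. On $Q=\{|x'|<2,\ 0<t<1\}$ we introduce coordinates by
\[
x_n\ =\ t+(\theta_{\gamma t}*\varphi)(x')\ ,\qquad\text{so that}\quad\tfrac12\leq\frac{\p x_n}{\p t}\leq\tfrac32\ .
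\]
Call a function $a\in C^\infty(\overline Q)$ \emph{tame} if, with constants independent of $\eps$,
\[
|a|+t|\nabla a|\ \leq\ C\ ,\qquad\int_Qt\,|\nabla a|^2\,dx'dt\ \leq\ C\ .
\]
Sums, products and smooth functions of tame functions are tame. The first derivatives of $x_n$ are tame, by Plancherel's theorem. Indeed, each entry of $t\nabla^2x_n$ is a convolution of $\nabla\varphi$ with a dilate of a fixed compactly supported kernel of mean zero. In the new coordinates we therefore have, for $j\geq1$,
\[
X_j\ =\ p_j\p_t+V_j\ ,\qquad V_j\ =\ \sum_{i<n}v_{ji}\,\p_i\ ,
\]
with $p_j$ tame. The $v_{ji}$ are the original coefficients composed with the change of variable, so both $v_{ji}$ and $\p_tv_{ji}$ are tame. Since $V_1=0$ and $p_1\geq2/3$, every function $w$ satisfies
\begin{equation}\label{control}
|\p_tw|+|V_jw|\ \leq\ C|Xw|\ ,\qquad\text{where}\quad|Xw|^2=\sum_{j\geq1}(X_jw)^2\ .
\end{equation}

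The original adjoint has the form $L^*=\sum_jX_j^2+X_0'+c$, where $c$ is bounded and the vector field $X_0'$ has tame coefficients in the new coordinates. Write $u=te^w$, so that $w$ is smooth up to $t=0$. Dividing the inequality $L^*u\leq0$ by $e^w$, we find
\begin{equation}\label{logeq}
t|Xw|^2+\sum_jX_j(tX_jw)+tX_0'w+\sum_jX_jp_j+\sum_jp_jX_jw\ \leq\ C\ .
\end{equation}

\noindent\emph{Step 3: integration.} Let $\chi=\chi_1(x')\chi_2(t)$ be a cutoff with values in $[0,1]$ and compact support in $\{|x'|<2\}\times[0,1)$, such that $\chi_1=1$ for $|x'|\leq1$ and $\chi_2=1$ for $t\leq1/2$. Set
\[
\mathcal E\ =\ \int_Qt\chi^2|Xw|^2\ .
\]
We call a quantity \emph{harmless} if its absolute value is at most $C(1+\mathcal E^{1/2})$. We average over $s\in(1/4,1/2)$ the inequality
\[
\int_0^s|w|\,dt\ \leq\ s\,|w(x',s)|+\int_0^st\,|\p_tw|\,dt\ .
\]
By \eqref{control} and the interior bound for $\log u$, this shows that $\int_Q\chi|w|$ is harmless. By the Cauchy-Schwarz inequality, so is $\int_Qt\chi(1+|\nabla a|)|Xw|$ for tame $a$. We shall also use the identity
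\begin{equation}\label{null}
\int_Qa\,\p_ib\ =\ \int_Qt\,\big(\p_ia\,\p_tb-\p_ta\,\p_ib\big)\ ,\qquad i<n\ ,
\end{equation}
valid when $a$ is supported in $\operatorname{supp}\chi$. It follows by integrating by parts first in $t$ and then in $x_i$.

We multiply \eqref{logeq} by $\psi=\chi^2/|p|^2$, where $|p|^2=\sum_{j\geq1}p_j^2$, and integrate over $Q$. The first term is at least $c\,\mathcal E$. The second and the third are
\[
-\sum_j\int t\,\dv(\psi X_j)\,X_jw\qquad\text{and}\qquad-\int\dv(t\psi X_0')\,w\ .
\]
Both are harmless, the latter because $|\dv(t\psi X_0')|\leq C\chi$. The fourth term equals
\[
\int\chi^2\,\p_t\log|p|\ +\ \sum_{i,j}\int\psi v_{ji}\,\p_ip_j\ .
\]
It is bounded, by an integration in $t$ and by \eqref{null}. The fifth term equals
\[
-\int\chi_1^2\,w(x',0)\,dx'\ -\ \int\p_t(\chi^2)\,w\ +\ \sum_{i,j}\int\psi p_jv_{ji}\,\p_iw\ .
\]
The middle integral is harmless. By \eqref{null}, the last sum is
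\[
\sum_{i,j}\int t\,\p_i(\psi p_jv_{ji})\,\p_tw\ -\ \sum_j\int t\,\p_t(\psi p_j)\,V_jw\ -\ \sum_{i,j}\int t\,\psi p_j(\p_tv_{ji})\,\p_iw\ .
\]
The first two of these are harmless by \eqref{control}. In the third, $\p_iw$ is not controlled by $|Xw|$, and we integrate by parts in $x_i$. Since $\p_tv_{ji}$ is tame, the result is bounded by $C\int\chi|w|$. Altogether,
\[
\int\chi_1^2\,w(x',0)\,dx'\ \geq\ c\,\mathcal E-C(1+\mathcal E^{1/2})\ \geq\ -C\ .
\]

Now $w(x',0)=\log\p_tu(x',0)$, so \eqref{density} gives $\int\chi_1^2\log k\,dx'\geq-C$. Since $\int\log^+k\leq\int k\leq|U|$, we infer that $\int_{E'}\log k\geq-C$. Jensen's inequality yields $\int_{E'}k\geq|E'|e^{-C/|E'|}$.
\end{proof}

\section{\textbf{Absolute continuity of harmonic measure}}\label{S:proofs}

\begin{proof}[\textbf{Proof of Theorem \ref{T:main}}]
In \eqref{split} we take $\beta_j=0$ and $Y=X_0$. Let $E\subset\p D\cap B(y_o,r_o/4)$ be compact with $\sigma_X(E)=0$, and let $E'$ be its projection. By \eqref{markov} and Proposition \ref{P:short}, for every $t$ and every small $\eps$,
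\begin{equation}\label{limit}
\omega_t(E)\ \leq\ 8C_t\int_{E_\eps}\lambda_\eps\,dx'\ .
\end{equation}
As $\eps\to0$ the functions $\lambda_\eps$ remain bounded and the sets $E_\eps$ decrease to $E'$. If $\sigma(E)=0$, then $\omega_t(E)=0$ for all $t$. This proves that $\omega\ll\sigma$.

Next we show that $\omega$ does not charge $\{W=0,\ \langle X_0,\nu\rangle\leq0\}$. Since $\omega\ll\sigma$, by the theorems of Egorov and Lusin it suffices to treat compact subsets $E$ such that $\varphi$ is uniformly differentiable on $E'$ and $\nabla\varphi$ is continuous on $E'$. Whitney's extension theorem gives $\varphi_*\in C^1$ with $|\varphi-\varphi_*|=o(\dist(\cdot,E'))$. We subtract from $\varphi_*$ a suitable $C^1$ function of the regularized distance to $E'$, with zero value and zero derivative at the origin. In this way we may also assume that $\varphi_*\leq\varphi$ near $E'$. Patching $\varphi_*$ to $\varphi$ with a cutoff, we obtain a Lipschitz domain $D'\supset D$. Its boundary is $C^1$ near $E$, contains $E$, and has the same normal there. For $D'$ we have $\lambda_\eps\to|\nabla\rho|\langle X_0,\nu\rangle^+=0$ on $E'$. Hence \eqref{limit} gives $\omega(E;D')=0$, and \eqref{compare} gives $\omega(E;D)=0$.

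Finally, let $\sigma_X(E)>0$. We must show that $\omega(E)>0$, and we are free to replace $E$ by a compact subset of positive surface measure. After relabeling, and changing the sign of $X_1$ if necessary, we may assume that at each point of $E$ the boundary has a tangent plane and $X_1$ points strictly inward. We pass to local coordinates in which $X_1=\p_n$. This preserves null sets and the form \eqref{L}. Each $y\in E$ is then the vertex of a cone
\[
\{x\mid M|x'-y'|<x_n-y_n<\ell\}\ \subset\ D\ .
\]
Shrinking $E$, we may assume that $M\geq1$ and $\ell$ do not depend on $y$, and that the diameter of $E$ is as small as we please. We translate, dilate, and multiply $L$ by a constant, so that $0\in E\subset B(0,1)$, $\ell\geq20M$ and $X_1=\p_n$ in $B(0,20M)$. Let $\varphi(x')=\min_{y\in E}\{y_n+M|x'-y'|\}$. Since the cones contain no point of $E$, the set $E$ lies on the graph of $\varphi$. The domain $U$ of Proposition \ref{P:lower} is contained in $D$. That proposition and \eqref{compare} give $\omega(E)>0$.
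\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:pole}}]
We first recall why, under \eqref{weak}, $u=H_f$ is a smooth solution of $Lu=0$ for every bounded Borel $f$. Extend $u$ by zero. On compact subsets of $D$ one has $\PP_x(\tau\leq t)=O(t^2)$, and hence $\mathcal P_tu-u=O(t^2)$ by the Markov property. It follows that $Lu=0$ in the sense of distributions. By \cite{H}, $u$ agrees a.e. with a smooth function $\tilde u$.

Fix $x\in D$ and consider the measure $G_\lambda(A)=\EE_x\int_0^\tau e^{-\lambda t}\mathbf 1_A(\xi_t)\,dt$. It solves $(\lambda-L^*)G_\lambda=\delta_x$, so it is smooth in $D\setminus\{x\}$. It has no atom at $x$. To see this, test the equation with $r^q\psi((\cdot-x)/r)$, where $\psi\in C_0^\infty$, and let $r\to0$. One takes $q=2$ if $X_j(x)\neq0$ for some $j\geq1$. Otherwise $X_0(x)\neq0$, and one takes $q=1$. Consequently $\lambda\int u\,dG_\lambda=\lambda\int\tilde u\,dG_\lambda$, and letting $\lambda\to\infty$ we obtain $u(x)=\tilde u(x)$.

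By hypoellipticity and the closed graph theorem, all integrable solutions satisfy $\sup_F|u|\leq C_F\|u\|_{L^1(D)}$. For $u(x)=\omega^x(E)$ this is (i). Under \eqref{strong}, Bony's strong maximum principle \cite{B} shows that if this function vanishes at one point, then it vanishes identically. Thus $\omega\ll\omega^x$, and the first part of (ii) follows from Theorem \ref{T:main}.

It remains to check that $\sigma(\Sigma)=0$ when $D$ is $C^{1,1}$, a fact due to Derridj \cite{De} for smooth domains. Let $Z,Z'$ be smooth vector fields. The functions $Z\rho$ and $Z'\rho$ are Lipschitz on $\p D$, so their tangential derivatives vanish a.e. on the set where both functions vanish. At a.e. point of that set we thus have $[Z,Z']\rho=Z(Z'\rho)-Z'(Z\rho)=0$. By induction, all commutators of $X_1,...,X_m$ are tangent to $\p D$ a.e. on $\Sigma$. In view of \eqref{strong}, $\sigma(\Sigma)=0$.
\end{proof}

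\begin{proof}[\textbf{Proof of Theorem \ref{T:L2}}]
Here $\langle X_0,\nu\rangle=0$ on $\Sigma$, so mutual absolute continuity follows from Theorems \ref{T:main} and \ref{T:pole}. In \eqref{split} we now take $\beta_j=\dv X_j$ and $Y=0$. Proposition \ref{P:short}, applied in finitely many charts, gives $\eta>0$ and $g\in L^2(\p D,d\sigma)$ such that $d\omega_\eta\leq g\,d\sigma_X$.

By Chow's theorem and the support theorem \cite{SV1}, the lower semicontinuous function $\PP_x(\bar\tau<1)$ is positive on $\overline D$. Hence $\sup_x\PP_x(\tau>t)\leq Ce^{-ct}$. Since $L$ is symmetric, for $v\geq0$ we have
\[
\int_D\EE_x[v(\xi_t);\ \tau>t]\,dx\ =\ \int_Dv(y)\,\PP_y(\tau>t)\,dy\ \leq\ Ce^{-ct}\int_Dv\ .
\]
Inserting this in the first inequality of \eqref{markov}, we find $\omega\leq C_\eta\,\omega_\eta$. By Theorem \ref{T:pole}(i), $K(x,\cdot)\leq C_FC_\eta\,g$ for $x\in F$.
\end{proof}

\section{\textbf{The Dirichlet problem with $L^2$ data}}\label{S:DP}

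In this section $L$ is a sub-Laplacian satisfying \eqref{strong}, and $B_d$ denotes a ball of the distance $d$. The following facts hold near $\overline D$ and for small radii. The distance $d$ is a length distance inducing the Euclidean topology, with $|x-z|\leq Cd(x,z)$ and $d(x,e^{sX_j}x)\leq|s|$. Lebesgue measure is doubling \cite{NSW} and the Poincar\'e inequality holds \cite{J2}. Consequently Moser's Harnack and weak Harnack inequalities hold on metric balls, see for instance \cite{SC}. Applied to hitting probabilities, the latter gives:

\medskip

\noindent $(*)$ \emph{If $0<\kappa<1$ and $d(x,z)\leq r$, then the diffusion started at $x$ reaches $\overline B_d(z,\kappa r)$ before leaving $B_d(z,2r)$ with probability at least $c(\kappa)>0$.}

\medskip

We call $y\in\p D$ \emph{good} if $\p D$ has a tangent plane at $y$ and $W(y)>0$. By Theorem \ref{T:L2}, harmonic measure is carried by the good points. This is what allows us to dispense with a global accessibility hypothesis. At each good point we use a version of the box argument of Bass and Burdzy \cite{BB}, and we then follow the classical route to Fatou theorems, cf. \cite{HW}. Fix $x_o\in D$ and let
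\[
A_\kappa(y,r)\ =\ \{x\in D\mid d(x,y)\leq r\ ,\ d(x,\p D)\geq\kappa r\}\ .
\]
For $z\in D$ let $B_z=\overline B_d(z,d(z,\p D)/2)$, and let $v_z(x)$ be the probability that the diffusion started at $x$ reaches $B_z$ before time $\tau$.

\begin{lemma}\label{L:good}
Let $y$ be a good point.

(i) For every $\theta>0$ there is $\kappa>0$ with the following property. If $r<\kappa$ and $d(x,y)\geq r$, the $\PP_x$-probability of reaching $\overline B_d(y,r/2)$ before $\tau$ without meeting $A_\kappa(y,r)$ is at most $\theta$.

(ii) For every $\alpha>0$ there is $N$ such that, if $z\in\Gamma_\alpha(y)$ and $r=d(z,y)<1/N$, then
\[
v_z(x)\leq N\omega^x(B_d(y,10r))\quad\text{for all }x\in D\ ,\qquad\omega^{x_o}(B_d(y,50r))\leq Nv_z(x_o)\ .
\]

(iii) If $f\in C(\p D)$, then $H_f(x)\to f(y)$ as $x\to y$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
All constants may depend on $y$. The function $\ell(x)=\langle y-x,\nu(y)\rangle$ is Lipschitz for $d$, and one of the fields $Z=\pm X_j$ satisfies $Z\ell\geq c>0$ near $y$. For fixed $\Lambda$ and $r\to0$, one has $|\ell|=o(r)$ on $\p D\cap B_d(y,\Lambda r)$, with $D$ on the positive side. For fixed $\kappa$ and sufficiently small $r$ this has two consequences.

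(a) If $d(x,y)\leq r$ and $d(x,\p D)\leq\kappa r$, then $\ell(x)\leq C\kappa r$. So the ball of radius $\kappa r$ centered at $e^{-C_1\kappa rZ}x$ lies outside $D$. Similarly, $A_{\kappa_o}(y,r)$ contains the ball of radius $\kappa_or$ centered at $e^{rZ/2}y$. The constants $C_1\geq1$ and $\kappa_o$ do not depend on $\kappa$.

(b) If $x,z\in A_\kappa(y,r)$, then the diffusion from $x$ reaches $\overline B_d(z,\kappa r/2)$ before $\tau$ with probability at least $c(\kappa)$. Indeed, $e^{-\kappa rZ/2}x\in D$, so $\ell(x)\geq c\kappa r$, and likewise for $z$. Join $x$ to $z$ by a curve in $B_d(y,2r)$, and take its image under $e^{\Lambda rZ}$, with $\Lambda$ large. Connect $x$ and $z$ to the ends of this image by integral curves of $Z$. The resulting curve lies in $B_d(y,(\Lambda+2)r)$, and $\ell\geq c\kappa r$ on it. Its distance from $\p D$ is therefore at least $c'\kappa r$. By doubling, it is covered by a bounded number of balls of radius much smaller than $c'\kappa r$, and we apply $(*)$ along a chain of them.

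To prove (i), consider the spheres about $y$ with radii $r,\ r-4C_1\kappa r,\ r-8C_1\kappa r,...$, down to $r/2$. Suppose that the diffusion is on one of them, at a point of $D\setminus A_\kappa(y,r)$. By (a) and $(*)$, it leaves $D$ before reaching the next sphere with probability at least $c$, independently of $\kappa$. The probability in (i) is thus at most $(1-c)^{\lfloor1/(8C_1\kappa)\rfloor}$. This is less than $\theta$ for a small $\kappa$ and all sufficiently small $r$. Decreasing $\kappa$ only enlarges $A_\kappa$, so we may arrange that the bound holds for all $r<\kappa$.

Next apply (a) with $x=y$ and $\kappa=1/C_1$. By $(*)$, the diffusion started in $B_d(y,2r)$ leaves $D$ before leaving $B_d(y,7r)$ with probability at least $c$. The strong Markov property gives the first inequality in (ii), and iteration over the scales gives (iii).

For the second inequality, let $q(r)$ and $q_\kappa(r)$ be the $\PP_{x_o}$-probabilities of reaching $\overline B_d(y,r)$ and $A_\kappa(y,r)$, respectively, before $\tau$. By (a) and (b), for $\kappa\leq\kappa_o$ and small $r$,
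\[
q_\kappa(r)\leq C_\kappa\,q_{\kappa_o}(r)\ ,\qquad0<q_{\kappa_o}(r)\leq C_2\,q_{\kappa_o}(r/2)\ .
\]
Use (i) with $\theta=1/(2C_2)$. It gives $q(r/2)\leq q_\kappa(r)+\theta q(r)$, whence
\[
\frac{q(r/2)}{q_{\kappa_o}(r/2)}\ \leq\ C_2C_\kappa+\frac12\ \frac{q(r)}{q_{\kappa_o}(r)}\ .
\]
So $q\leq Cq_{\kappa_o}$ at all small dyadic radii. If $s\in[50r,100r)$ is dyadic, then
\[
\omega^{x_o}(B_d(y,50r))\ \leq\ q(s)\ \leq\ Cq_{\kappa_o}(s)\ \leq\ C'v_z(x_o)\ .
\]
In the last step we used (b) at radius $s$, with $\kappa=\min\{\kappa_o,1/(100(1+\alpha))\}$.
\end{proof}

\begin{lemma}\label{L:bounded}
Let $u\geq0$ and $Lu=0$ in $D$. For $\sigma_X$-a.e. $y$ and every $\alpha$, the function $u$ is bounded in $\Gamma_\alpha(y)$ near $y$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Fix $\alpha$ and $N$. Let $F$ be the set of good points at which Lemma \ref{L:good}(ii) holds with these constants and near which $u$ is unbounded in $\Gamma_\alpha$. Given $\lambda>0$, choose for each $y\in F$ a point $z\in\Gamma_\alpha(y)$ with $u(z)>\lambda$ and $d(z,y)$ small. The Vitali covering lemma gives countably many pairs $(y_i,z_i)$ such that, with $r_i=d(z_i,y_i)$, the balls $B_d(y_i,10r_i)$ are disjoint and the balls $B_d(y_i,50r_i)$ cover $F$. By Lemma \ref{L:good}(ii), $\sum_iv_{z_i}\leq N$ in $D$.

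Let $S$ be the hitting time of the union of finitely many of the balls $B_{z_i}$. On these balls $u\geq c\lambda$, by the Harnack inequality. Since $u(\xi_t)$ is a nonnegative local martingale up to time $\tau$, the sum over this finite family satisfies
\[
\sum_iv_{z_i}(x_o)\ =\ \EE_{x_o}\Big[\sum_iv_{z_i}(\xi_S);\ S<\tau\Big]\ \leq\ N\,\PP_{x_o}(S<\tau)\ \leq\ \frac{CNu(x_o)}{\lambda}\ .
\]
By Lemma \ref{L:good}(ii) again, $F$ lies in an open set of $\omega^{x_o}$-measure at most $CN^2u(x_o)/\lambda$. We let $\lambda\to\infty$ and use $\sigma_X\ll\omega^{x_o}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:DP}}]
By Theorem \ref{T:L2}, $\int|f|\,d\omega^x\leq C_F\|fW\|_{L^2(d\sigma)}$ for $x\in F$. Truncating $f$, we see that $LH_f=0$. Write $f=f_k+g_k$, with $f_k$ continuous and $\int|g_k|\,d\omega^{x_o}\leq4^{-k}$. Then $g_k\to0$ $\sigma_X$-a.e., and $u=\sum_k2^kH_{|g_k|}$ is a nonnegative solution, by the Harnack inequality. At a good point $y$, Lemma \ref{L:good}(iii) gives, as $x\to y$ in $\Gamma_\alpha(y)$,
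\[
\limsup|H_f(x)-f(y)|\ \leq\ 2^{-k}\limsup u(x)+|g_k(y)|\ .
\]
By Lemma \ref{L:bounded}, the right-hand side tends to zero for $\sigma_X$-a.e. $y$.

For uniqueness, we claim that almost surely the path meets some $\Gamma_\alpha(\xi_\tau)$ arbitrarily close to $\xi_\tau$. By doubling there is $Q$ such that each subset of $\p D$ is covered by $C2^{kQ}$ balls of radius $2^{-k}$ centered in it. Let $F_N$ be the set of good points where Lemma \ref{L:good}(i) holds with $\theta=2^{-Q-1}$ and $\kappa=1/N$. Fix a large $i_o$, and cover $F_N$ in this way, with $k>i_o$. Suppose that a path from $x_o$ exits at $\tilde y\in F_N$ and avoids $\Gamma_{2N}(\tilde y)\cap\overline B_d(\tilde y,2^{1-i_o})$. Then, for one of the centers $y$, it reaches $\overline B_d(y,2^{-k})$ without meeting any of the sets $A_{1/N}(y,2^{-i})$, $i_o\leq i<k$. By the strong Markov property this has probability at most $C2^{kQ}\theta^{k-i_o}$, which tends to zero as $k\to\infty$. Since $\xi_\tau$ is almost surely good, the claim follows.

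Now let $Lv=0$ and $|v|\leq H_g$, and let $v$ have the nontangential limit $f$ $\sigma_X$-a.e., hence $\omega^{x_o}$-a.e. Along the exit times from an exhaustion of $D$, $v(\xi)$ is a martingale dominated by conditional expectations of $g(\xi_\tau)$. It is thus uniformly integrable, and $v(\xi_t)$ converges almost surely as $t\uparrow\tau$. By the claim, the limit is $f(\xi_\tau)$. Hence $v(x_o)=H_f(x_o)$, and $x_o$ was arbitrary.
\end{proof}

\section{\textbf{Examples and some open problems}}\label{S:ex}

\paragraph{\bf The exponent and the measure.}
The exponent $2$ in Theorem \ref{T:L2} cannot be increased uniformly over Lipschitz domains. For the Laplacian in a plane sector of aperture $\vartheta$, the Poisson kernel behaves like $|y|^{\pi/\vartheta-1}$ at the vertex, and one can let $\vartheta\to2\pi$.

Nor can $\sigma_X$ be replaced by $\sigma$ in the statement of mutual absolute continuity. For every $\alpha<1$, Balogh \cite{Ba} constructed $C^{1,\alpha}$ surfaces in the Heisenberg group with $\sigma(\Sigma)>0$. By Theorem \ref{T:L2}, harmonic measure vanishes on such a set. In particular, $C^{1,1}$ cannot be weakened to $C^{1,\alpha}$ in Theorem \ref{T:pole}(ii).

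\medskip

\paragraph{\bf The effect of a drift.}
For general operators, the Poisson kernel in Theorem \ref{T:pole}(i) has no better Lebesgue exponent than $1$.

\begin{prop}\label{P:heat}
Let $L=\p_x^2+\p_t$ in $\R^2$. There exist a bounded Lipschitz domain and a pole for which the Poisson kernel belongs to no $L^p(d\sigma)$ with $p>1$.
\end{prop}

\begin{proof}[\textbf{Proof}]
Let $\ell_k=4^{-k!}$, and set
\[
F_k=[\ell_k,2\ell_k]\cap\ell_{k+1}\mathbb Z\ ,\qquad F=\{0\}\cup\bigcup_{k\geq1}F_k\ .
\]
Take $D=\{|x|<2,\ -1<t<\dist(x,F)\}$, with pole $z=(0,-1/2)$. Fix $k$, put $r=\ell_{k+1}$, and let $E_k$ be the part of the top of $D$ where $t\leq r^2$. The sets $F_1,...,F_k$ have at most $C/r$ points in all, and the rest of $F$ lies in $[0,2r]$. Hence $\sigma(E_k)\leq Cr=C\ell_k^{k+1}$.

With probability at least $c\,\ell_k$, the diffusion reaches the level $t=0$ at a point $x\in[\ell_k,2\ell_k]$ without having left $D$ earlier. It is then within distance $r$ of $F$. With conditional probability at least $c$, its $x$-coordinate hits $F$ by the level $t=r^2$ and before hitting $\pm2$. In that event it exits through $E_k$. Thus $\omega^z(E_k)\geq c\,\ell_k$. If the kernel were in $L^p$, H\"older's inequality would give $\ell_k\leq C\ell_k^{(k+1)(1-1/p)}$, which fails for large $k$.
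\end{proof}

\paragraph{\bf Open problems.}
In Dahlberg's theorem the kernel lies in $L^{2+\eps}$, with $\eps$ depending on the domain. We do not know whether this holds in Theorem \ref{T:L2}. We also do not know which maximal function estimate should accompany Theorem \ref{T:DP} when $\sigma_X$ is not doubling. Finally, our proof needs a $C^1$ stochastic flow, and it is for this reason that $L$ is written as a sum of squares. It would be interesting to decide whether Theorem \ref{T:main} holds for every operator with a smooth nonnegative coefficient matrix, whose square root is in general only Lipschitz.

\end{document}
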